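\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,indentfirst}
\newtheorem{statement}{Statement}[section]
\theoremstyle{definition}
\newtheorem{definition}[statement]{Definition}
\theoremstyle{plain}
\newtheorem{theorem}[statement]{Theorem}
\newtheorem{lemma}[statement]{Lemma}
\newtheorem{proposition}[statement]{Proposition}
\newtheorem{remark}[statement]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks[4]
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Exponential mixing of the dynamical $\Phi^4_3$ model in a non-zero external field at all temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}
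\maketitle

\begin{abstract}
\noindent
We study the stochastic quantisation equation on a three-dimensional torus of arbitrary side $L$:
\[
\partial_t\Phi=\Delta\Phi-\lambda\Phi^3-(r-\infty)\Phi+h+\sqrt2\,\xi ,
\]
where $\xi$ is a space-time white noise. For every $\lambda>0$, every $r\in\R$ and every $h\neq0$, we prove that two solutions driven by the same noise approach each other exponentially fast, with constants that depend neither on the initial values nor on $L$. It follows that the dynamics has a spectral gap uniformly in the volume, and that exponential mixing holds for every infinite-volume limit. Earlier volume-uniform results require small coupling or high temperature, and for $h=0$ the conclusion is false at low temperature.

The comparison principle turns the $L^1$ distance between solutions into a difference of means. The obstacle is that renormalisation destroys the dissipativity of the drift. We show that the drift is still dissipative in the mean along laws with an increasing density. This rests on a weak spatial mixing estimate for the $\Phi^4_3$ measure in a field, which we also prove.
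\par\vspace{3mm}
\noindent\textbf{Keywords:} $\Phi^4_3$ model; external field; comparison principle; correlation inequalities; weak spatial mixing; exponential mixing; spectral gap.
\vskip 0.3cm
\noindent\textbf{AMS Subject Classification:} Primary 60H17; Secondary 81T08, 82C20.
\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the dynamical $\Phi^4_3$ model in a constant external field:
\begin{align}\label{spde}
\left\{
\begin{aligned}
\partial_t\Phi&=\Delta\Phi-\lambda\Phi^3-(r-\infty)\Phi+h+\sqrt2\,\xi,\quad t>0,\ x\in\R^3/L\mathbb Z^3,\\
\Phi(0)&=u .
\end{aligned}
\right.
\end{align}
Here $\xi$ is a space-time white noise, $\lambda>0$ is the coupling, $h\in\R$ is the field, and $r\in\R$ plays the role of the temperature. The symbol $\infty$ stands for the mass renormalisation, which is recalled in Section 2.

On a fixed torus the equation is well understood. We refer to \cite{H} for the local theory, to \cite{HM,ZZ} for lattice approximations, to \cite{MW} for global bounds and to \cite{HMa,HS} for ergodicity. The last two works do not control the rate of convergence as $L\to\infty$.

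Estimates that are uniform in the volume are known at high temperature. Bauerschmidt and Dagallier \cite{BD} proved a log-Sobolev inequality when the zero-field susceptibility is bounded. From it, Bauerschmidt, Dagallier and Weber \cite{BDW} derived the uniqueness of the invariant measure of the two-dimensional equation above the critical temperature. Duch, Hairer, Yi and Zhao \cite{DHYZ} proved exponential ergodicity on $\R^3$ for small $\lambda$, and pointed to the low temperature dynamics as a direction for further study. See \cite{DG} for a fractional model. When $h=0$ and $r$ is very negative, the spectral gap tends to zero as $L\to\infty$ \cite{CGW}.

The Lee--Yang theorem suggests that any $h\ne0$ should restore fast relaxation, however low the temperature. Static results of this kind are classical, see for instance \cite{GRS}. For the Glauber dynamics of the Ising model, Martinelli and Olivieri \cite{MO} reduced the question to weak spatial mixing, which in a field is studied in \cite{SS,Ott}. These arguments use a fixed mesh and the exact coalescence of discrete spins. For (\ref{spde}) we know of no volume-uniform relaxation estimate at or below the critical temperature. A small field there has to remove the wrong phase by nucleation, so no perturbative argument is available.

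Our starting point is an idea of Shang, Zhai and Zhang \cite{SZZ}, who treated reaction-diffusion equations on the line with a dissipative drift. They place two solutions below a third one by the comparison principle. The $L^1$ norm of an ordered difference is then an expectation, the noise drops out, and dissipativity gives exponential decay with no energy identity. The drift of (\ref{spde}) is far from dissipative, since its linear coefficient tends to $+\infty$ as the regularisation is removed. However, the argument only sees the \emph{mean} of the drift, and only along the dominating solution, whose initial law we are free to choose.

\vskip 0.3cm
The results are as follows. They hold for all $\lambda>0$ and $r\in\R$.
\begin{itemize}
\item[I.] Dissipativity in the mean: along laws with an increasing density, the mean drift controls the excess of magnetisation up to a boundary term (Theorem \ref{core}).
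\item[II.] Weak spatial mixing: if $h\ne0$, the influence of a rough boundary field on the centre of a box decays faster than any power of its side, uniformly in the mesh (Proposition \ref{wsm} and Theorem \ref{influence}).
\item[III.] Exponential contractivity: if $h\neq0$, then for all $L$, all initial values $u,u'$ and all $t\ge1$,
\[
\E\|\Phi_L(t;u)-\Phi_L(t;u')\|_{L^1_\varrho}\le Ce^{-\gamma t},\qquad \gamma=\exp\big(-C(1+|h|^{-24})\big),
\]
where $L^1_\varrho$ is a weighted $L^1$ space (Theorem \ref{contr}).
\item[IV.] Exponential mixing: the spectral gap is at least $\gamma$ on every torus (Theorem \ref{mix}), and the mixing estimate passes to every infinite-volume limit (Theorem \ref{whole}).
\end{itemize}

Several ingredients come from elsewhere. The combination of stochastic localisation \cite{El} with the Ding--Song--Sun inequality \cite{DSS} is due to \cite{BD}, see also \cite{CE}. We use it to build a coupling, in the spirit of \cite{KM}. That monotone reversible dynamics preserve increasing densities is familiar from \cite{PW}. Averaging over a field in order to compare a volume term with a boundary term is a standard device for random field models, see \cite{AP}. The general scheme, from weak spatial mixing to exponential ergodicity, is that of \cite{MO}, although the proof is different.

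Section 2 contains the setting and the results that we quote. Section 3 gives estimates for the measure with a large additional mass. Sections 4, 5, 6 and 7 are devoted to I, II, III and IV respectively.

\vskip 0.3cm
\noindent\textbf{Convention on constants.} The letters $c$, $C$ stand for positive numbers that depend only on $\lambda$ and on the bound $r_0$ in (H1) below, and need not be the same at each occurrence. Any further dependence is shown by a subscript, as in $C_{L,h}$. No constant depends on the mesh.

\section{Framework}

We work under the following hypotheses.
\vskip 0.3cm
\noindent{\bf (H1)} $\lambda>0$ and $|r|\le r_0$, where $r_0<\infty$ is arbitrary.

\noindent{\bf (H2)} $h\neq0$.
\vskip 0.3cm

Let $L\in\mathbb N$, $\eps\in\{2^{-n}:n\ge1\}$ and $\Lambda=\eps\mathbb Z^3/L\mathbb Z^3$. On $\Lambda$ we write $\int f=\eps^3\sum_xf(x)$, $(f,g)=\int fg$ and $|A|=\int\one_A$. The norms $\|\cdot\|_p$, the gradient $\nabla$ on $\R^\Lambda$ and the action of kernels all refer to this integral. Inequalities between functions or kernels are pointwise. We denote by $|x|$ the distance from $x$ to $0$ in the supremum norm of the torus, and put $B_R=\{|x|<R\}$. With $\Delta$ the nearest-neighbour Laplacian and $\mathsf C=(1-\Delta)^{-1}(0,\cdot)$, set
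\[
a=r-3\lambda\mathsf C(0)+6\lambda^2\|\mathsf C\|_3^3,\qquad\text{so that}\quad |a|\le C\eps^{-1}.
\]
This is the convention of \cite{BD}. Our lattice estimates are uniform in $|r|\le r_0$, so they also cover counterterms that differ from this one by a bounded amount. The lattice equation is
\begin{align}\label{sde}
d\phi_t=(\Delta\phi_t-\lambda\phi_t^3-a\phi_t+h)\,dt+\sqrt2\,dW_t,\qquad\phi_0=u,
\end{align}
where $dW$ is the average of $\xi$ over lattice cells. It has a unique global solution $\phi_t(u)$. The difference of two solutions solves a linear system with non-negative off-diagonal coefficients, which gives the comparison principle
\begin{align}\label{comp}
u\le u'\quad\Longrightarrow\quad\phi_t(u)\le\phi_t(u').
\end{align}

Fix $\alpha>\frac12$ close to $\frac12$, and let $E_L$ be the closure of the smooth $L$-periodic functions in the H\"older--Besov space $\mathcal C^{-\alpha}$.

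\begin{definition}
For smooth $u$, the solution $\Phi_L(t;u)$ of (\ref{spde}) is the limit in probability of $\phi_t(u|_\Lambda)$ as $\eps\to0$, in the sense of distributions. It is extended to $u\in E_L$ by continuity.
\end{definition}

For $h=0$ the following is known \cite{H,HM,ZZ,MW}. The limit exists for all $t>0$. The map $u\mapsto\Phi_L(\cdot\,;u)$ is almost surely continuous from $E_L$ to $C([0,\infty),E_L)$ and defines a Markov process. Moreover,
\begin{align}\label{cdfi}
\sup_{u\in E_L}\|\Phi_L(1;u)\|_{\mathcal C^{-\alpha'}}<\infty\quad\text{a.s., for every }\alpha'\in(\tfrac12,\alpha).
\end{align}
On a torus and a bounded time interval, the laws of $\sqrt2\xi$ and $\sqrt2\xi+h$ are equivalent by the Cameron--Martin theorem. Hence these facts hold for every $h$.

We view periodic distributions as distributions on $\R^3$. With $\varrho(x)=e^{-|x|}$, $x\in\R^3$, put
\[
\|v\|_{L^1_\varrho}=\sup\{\langle v,\psi\rangle:\psi\in C_c^\infty(\R^3),\ |\psi|\le\varrho\}\in[0,\infty].
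\]
For a function this equals $\int|v|\varrho\,dx$. It is lower semicontinuous under convergence of distributions. The corresponding Wasserstein distance is denoted by $W_1$.

\vskip 0.3cm
For a mass profile $\sigma:\Lambda\to[0,\infty)$ and a field $y:\Lambda\to\R$, define
\[
\mu_{\sigma,y}(d\phi)\propto\exp\Big(-\int\Big[\frac12\phi(-\Delta\phi)+\frac\lambda4\phi^4+\frac{a+\sigma}2\phi^2-y\phi\Big]\Big)d\phi .
\]
Equation (\ref{sde}) is reversible with respect to $\pi:=\mu_{0,h}$. Let $m_\sigma(y)$ be the mean and $\Sigma_{\sigma,y}$ the covariance kernel of $\mu_{\sigma,y}$, so that $\Sigma_{\sigma,y}$ is the derivative of $m_\sigma$ at $y$. Set
\[
G_\sigma=\Sigma_{\sigma,0},\qquad\chi(\sigma)=\|G_\sigma1\|_\infty,\qquad M(z)=m_0(z)\quad\text{for constant }z .
\]
For constant $s$ we write $G_s(x,x')=G_s(x-x')$. Stochastic domination is denoted by $\preceq$, and we use freely that it can be realised by an ordered coupling.

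We need the following known results. Those first proved for Ising models carry over to $\mu_{\sigma,y}$ by the approximation of Simon and Griffiths \cite{SG}.

\vskip 0.2cm
\noindent{\bf (C1)} (FKG and Griffiths inequalities, see \cite{GJ}.) Increasing functions are positively correlated under $\mu_{\sigma,y}$. In particular, $\mu_{\sigma,y}$ is stochastically increasing in $y$. If $y\ge0$, the expectations of monomials are non-negative and decreasing in $\sigma$.

\vskip 0.2cm
\noindent{\bf (C2)} (\cite[Theorem 1.1]{DSS}; see also \cite[Section 2]{BD} and \cite{ABBD}.) For every $y$ and every $\delta\ge0$,
\[
0\le m_\sigma(y+\delta)-m_\sigma(y)\le2m_\sigma(\delta/2),\qquad0\le\Sigma_{\sigma,y}\le G_\sigma .
\]

\noindent{\bf (C3)} (\cite{Le,EM}.) If $g,g'\ge0$, then $\Sigma_{\sigma,g+g'}\le\Sigma_{\sigma,g-g'}$.

\vskip 0.2cm
Since (C3) is usually stated for special fields, we recall the proof. Take independent samples $\phi,\phi'$ of $\mu_{\sigma,g+g'}$ and $\psi,\psi'$ of $\mu_{\sigma,g-g'}$, and make the orthogonal change of variables
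\begin{gather*}
2z_1=\phi+\phi'+\psi+\psi',\qquad2z_2=\phi+\phi'-\psi-\psi',\\
2z_3=\phi-\phi'+\psi-\psi',\qquad2z_4=-\phi+\phi'+\psi-\psi'.
\end{gather*}
The sum of the fourth powers becomes a polynomial in the $z_i^2$ minus $6z_1z_2z_3z_4$. The field terms become $2gz_1+2g'z_2$. Expanding the exponential shows that all monomials in the $z_i$ have non-negative expectation. Finally, $(\Sigma_{\sigma,g-g'}-\Sigma_{\sigma,g+g'})(x,x')=\E[z_3(x)z_4(x')+z_4(x)z_3(x')]$.

By (C3), $\Sigma_{\sigma,g}$ decreases in $g\ge0$. Therefore, for $g,\delta\ge0$,
\begin{align}\label{ghs}
m_\sigma(g+\delta)\le m_\sigma(g)+\Sigma_{\sigma,g}\delta,\qquad\Sigma_{\sigma,g}\,g\le m_\sigma(g).
\end{align}

The next three results concern a constant mass $s$ and zero field.

\vskip 0.2cm
\noindent{\bf (C4)} (Lee--Yang theorem, \cite{SG,Ne}.) For $f\ge0$ there are $b,b_j\ge0$ with $\sum_jb_j<\infty$ and $\mu_{s,0}(e^{z(f,\phi)})=e^{bz^2}\prod_j(1+b_jz^2)$.

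\vskip 0.2cm
\noindent{\bf (C5)} (Infrared bound \cite{FSS} and skeleton inequalities \cite{BFS1,BFS2}.) For $p\ne0$ in the first Brillouin zone, $0\le\widehat G_s(p)\le C|p|^{-2}$. The fourth cumulant $u_4$ of $\mu_{s,0}$ satisfies $u_4\le0$ and
\[
6\lambda\mathsf T-18\lambda^2\mathsf B\le-u_4\le6\lambda\mathsf T,\qquad\mathsf T(x_1,\dots,x_4)=\int\prod_{i=1}^4G_s(x_i-z)\,dz .
\]
Here $\mathsf B$ is the sum, over the three pairings $\{i,j\},\{k,l\}$, of
\[
\iint G_s(x_i-z)G_s(x_j-z)G_s(z-z')^2G_s(x_k-z')G_s(x_l-z')\,dz\,dz' .
\]

\noindent{\bf (C6)} (\cite[Proposition 4.1]{BD}, with $\mu=m^2=1$ there.) There is an integrable function $\mathsf p$ on a half-line $[\mathsf m_0,\infty)$, depending only on $\lambda$, such that $|\chi(s)-(r+s)^{-1}|\le\mathsf p(r+s)$ whenever $r+s\ge\mathsf m_0$.

\vskip 0.3cm
Throughout, $Z$ denotes a white noise on $\Lambda$ that is independent of everything else: the $Z(x)$ are independent centred Gaussians of variance $\eps^{-3}$. If $\phi$ has law $\mu_{\sigma,y}$ and $\kappa\ge0$ is a function, we call
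\[
Y=y+\kappa\phi+\sqrt\kappa\,Z
\]
the \emph{$\kappa$-observation} of $\phi$. By Bayes' formula, the conditional law of $\phi$ given $Y$ is $\mu_{\sigma+\kappa,Y}$. Coupling $\phi$ below a sample of $\mu_{\sigma,y+e}$ and using (C1), we get for deterministic $e\ge0$
\begin{align}\label{obs}
\E\,\mu_{\sigma+\kappa,Y}=\mu_{\sigma,y},\qquad\E\,\mu_{\sigma+\kappa,Y+e}\preceq\mu_{\sigma,y+e}.
\end{align}
This yields inequalities of Simon--Lieb type \cite{Si,Li} in an arbitrary field.

\begin{lemma}\label{SL}
Let $\sigma,\kappa,\delta,g\ge0$, let $y$ be arbitrary, and put $v=m_\sigma(y+\delta)-m_\sigma(y)$. Then
\begin{align}\label{sl0}
v\le2m_{\sigma+\kappa}(g)+\Sigma_{\sigma+\kappa,g}(\delta+\kappa v).
\end{align}
In particular, $v\le G_{\sigma+\kappa}(\delta+\kappa v)$, and
\begin{align}
\Sigma_{\sigma,y}&\le G_{\sigma+\kappa}+G_{\sigma+\kappa}\,\kappa\,\Sigma_{\sigma,y},\label{sl1}\\
G_\sigma&\le G_{\sigma+\kappa}+G_\sigma\,\kappa\,G_{\sigma+\kappa}.\label{sl2}
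\end{align}
\end{lemma}

\begin{proof}
Couple $\phi\sim\mu_{\sigma,y}$ and $\phi+w\sim\mu_{\sigma,y+\delta}$ with $w\ge0$, so that $\E w=v$. With the same $Z$, their $\kappa$-observations are $Y$ and $Y+\delta'$, where $\delta'=\delta+\kappa w$. By (\ref{obs}) and (C2),
\[
v=\E[m_{\sigma+\kappa}(Y+\delta')-m_{\sigma+\kappa}(Y)]\le2\,\E\,m_{\sigma+\kappa}(g+\delta'/2).
\]
Now (\ref{ghs}) gives (\ref{sl0}). Taking $g=0$ and letting $\delta\to0$ along a fixed direction gives (\ref{sl1}). The transpose of (\ref{sl1}) at $y=0$ is (\ref{sl2}).
\end{proof}

\section{Large mass estimates}

Only (H1) is used in this section. Part (iii) below is where the quartic term is exploited: it makes the response to a large field strictly smaller than that of a free field of mass $s$.

\begin{proposition}\label{large}
There are constants $s_*\ge1$ and $c_0\in(0,1]$ such that the following hold.
\begin{itemize}
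\item[(i)] For $s\ge s_*$, we have $\frac1{2s}\le\chi(s)\le\frac1s+Cs^{-3/2}$ and $\|G_s\|_2^2\le Cs^{-1/2}$.
\item[(ii)] For $s_*\le s\le\eps^{-2}$, we have $\int G_s(x)e^{c_0\sqrt s|x|}dx\le C/s$.
\item[(iii)] For $s_*\le s\le\eps^{-2}$ and the constant field $z=s^{11/8}$, we have $m_s(z)\le\frac zs(1-cs^{-1/4})$.
\end{itemize}
\end{proposition}

\begin{proof}
We prove the three parts in turn, enlarging $s_*$ when necessary.

\textbf{Step 1.} Differentiation in $s$ gives
\begin{align}\label{ds}
-\partial_sG_s(x)=G_s*G_s(x)+\frac12\int u_4(0,x,z,z)\,dz .
\end{align}
Integrating in $x$ and using (C5), we get
\begin{align}\label{ric}
1-3\lambda\|G_s\|_2^2\le(1/\chi)'(s)\le1 .
\end{align}
Since $\widehat G_s\le\chi(s)$, Parseval's identity and the infrared bound give $\|G_s\|_2^2\le\chi(s)^2+C\chi(s)^{1/2}$.

As $\mathsf p$ is integrable, there are arbitrarily large $\mathsf m$ with $\mathsf p(\mathsf m)\le1/(2\mathsf m)$. Fix a large one and let $s_0=\mathsf m-r$. Then $\frac23\mathsf m\le1/\chi(s_0)\le2\mathsf m$. Since $\chi$ decreases, $3\lambda\|G_s\|_2^2\le\frac12$ for $s\ge s_0$, and (\ref{ric}) gives $1/\chi(s)\ge s/2$. Hence $\|G_s\|_2^2\le Cs^{-1/2}$. A second use of (\ref{ric}) gives $s-C\sqrt s\le1/\chi(s)\le s+C$, which proves (i).

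\textbf{Step 2.} Fix $0<p\le\eps^{-1}$. Taking $x_1\in[-L/2,L/2]$, put $T(s)=\int G_s(x)(\cosh(px_1)-1)\,dx$. Since $G_s$ is even in $x_1$, we have $\int(G_s*G_s)\cosh(px_1)\le(\chi+T)^2$. So (\ref{ds}) and $u_4\le0$ imply
\begin{align}\label{T}
-T'\le2\chi T+T^2 .
\end{align}
For $x\neq0$, integration by parts and (C1) give
\[
(s+a-\Delta)G_s(x)=-\lambda\mu_{s,0}\big(\phi(0)\phi(x)^3\big)\le0 .
\]
Multiply by $\cosh(px_1)-1$ and use $\Delta\cosh(px_1)\le2p^2\cosh(px_1)$. This gives $(s+a)T\le2p^2(\chi+T)$, and hence $\limsup_{s\to\infty}s^2T(s)\le2p^2$.

Let $I(s)=s^{-2}\exp(4Cs^{-1/2})$, with $C$ as in (i). Then $I'\le-2\chi I$, and (\ref{T}) becomes $(I/T)'\le I$. Integrating over $[s,\infty)$,
\[
\frac{I(s)}{T(s)}\ge\frac1{2p^2}-\frac{C}{s}.
\]
With $p=c_0\sqrt s$ and $c_0$ small, this gives $T(s)\le4p^2I(s)\le C/s$. The same holds for the other coordinates, and (ii) follows.

\textbf{Step 3.} Let $B=B_{s^{-1/2}}$, so that $|B|\asymp s^{-3/2}$. Put $X=(\one_B,\phi)$ and $g=G_s\one_B$. By (i) and (ii), $\int g\ge cs^{-5/2}$, and half of this mass lies in a set of volume at most $Cs^{-3/2}$. H\"older's inequality gives $\|g\|_4^4\ge cs^{-11/2}$.

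By (C4), the fourth cumulant of $X$ is $-12U$, where $U=\sum_jb_j^2$. By (C5) and Young's inequality,
\[
12U\ge(6\lambda-54\lambda^2\|G_s\|_2^2)\|g\|_4^4\ge cs^{-11/2}=cz^{-4}.
\]
Take the logarithmic derivative in (C4) and use $b_j\le\sqrt U$:
\begin{align*}
(\one_B,m_s(z\one_B))&=z(\one_B,G_s\one_B)-\sum_j\frac{2b_j^2z^3}{1+b_jz^2}\\
&\le z(\one_B,G_s\one_B)-\frac{2Uz^3}{1+\sqrt Uz^2}\le z(\one_B,G_s\one_B)-\frac cz .
\end{align*}
By (C2), $m_s(z)\le m_s(z\one_B)+zG_s\one_{B^c}$. Averaging over $B$, we obtain
\[
m_s(z)\le z\chi(s)-\frac c{z|B|}\le z\Big(\frac1s+Cs^{-3/2}-cs^{-5/4}\Big).
\]
This proves (iii).
\end{proof}

From now on we write $G_*=G_{s_*}$ and assume that $\eps\le1/s_*$. We shall often use the following consequence of (ii): for every set $A$,
\begin{align}\label{tail}
G_s\one_A(x)\le\frac Cs\,e^{-c_0\sqrt s\dist(x,A)},\qquad s_*\le s\le\eps^{-2}.
\end{align}

\section{Dissipativity in the mean}

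In this section (H1) holds and $h\in\R$ is arbitrary. Let $\cI$ be the set of probability measures $\nu=\rho\pi$ whose density $\rho\in L^2(\pi)$ is increasing and translation invariant. For $\nu\in\cI$ define
\[
\cM(\nu)=\nu(\phi(0))-\pi(\phi(0)),\qquad\cD(\nu)=\nu\big(\lambda\phi(0)^3+a\phi(0)-h\big).
\]
Thus $\cM$ is the excess of magnetisation and $-\cD$ is the mean drift. By (C1), $\pi\preceq\nu$. We fix a coupling
\begin{align}\label{couple}
\phi\sim\pi,\qquad\phi+w\sim\nu,\qquad w\ge0,\qquad\E w(x)=\cM(\nu)\quad\text{for all }x .
\end{align}
For a mass profile $\sigma$, set
\[
K(\sigma)=\liminf_{T\to\infty}\frac1T\exp\int_0^T\chi(\sigma+s)\,ds .
\]
Proposition \ref{large}(i) and (C1) give
\begin{align}\label{K}
K(s)\le C/s\quad\text{for }s\ge s_*,\qquad K(\sigma)\le Ce^{s_*\chi(\sigma)} .
\end{align}

\begin{theorem}\label{core}
Let $\nu\in\cI$ and $\sigma,f\ge0$, and let $Y$ be the $\sigma$-observation of $\phi$ in (\ref{couple}). Then $\cD(\nu)\ge0$ and
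\begin{align}\label{coreeq}
\cM(\nu)\int f\le K(\sigma)\,\cD(\nu)\int f+\E\big(f,\,m_\sigma(Y+\sigma w)-m_\sigma(Y)\big).
\end{align}
\end{theorem}

\begin{proof}
Put $X=(f,\phi)$. There are two steps.

\textbf{Step 1.} We construct $k\ge0$ with $\int k\le K(\sigma)\int f$ such that
\begin{align}\label{cov}
\Cov_{\mu_{\sigma,y}}(\rho,X)\le\big(k,\mu_{\sigma,y}(\nabla\rho)\big)
\end{align}
for every $y$ and every increasing $\rho\in C_b^1$.

Let $\beta$ be a standard Brownian motion for the inner product $(\cdot,\cdot)$, and consider
\begin{align}\label{loc}
dY_s=m_{\sigma+s}(Y_s)\,ds+d\beta_s,\qquad Y_0=y .
\end{align}
The drift is Lipschitz by (C2). Let $\psi\sim\mu_{\sigma,y}$ be independent of $\beta$, and let $\mathcal Z(s,y)$ be the normalising constant of $\mu_{\sigma+s,y}$. The law of $(y+s\psi+\beta_s)_{s\le T}$ has density $\mathcal Z(T,y+\beta_T)/\mathcal Z(0,y)$ with respect to that of $y+\beta$. Since $\nabla\log\mathcal Z(s,\cdot)=m_{\sigma+s}$, Girsanov's theorem identifies this law with the law of (\ref{loc}). Hence $Y_T/T$ converges in law to $\mu_{\sigma,y}$.

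For $\tau>0$, let $Y^\tau$ solve (\ref{loc}) from $y+\tau f$ with the same $\beta$. By (C2), $\delta_s=Y^\tau_s-Y_s$ satisfies $\delta_s'=A_s\delta_s$ with $0\le A_s\le G_{\sigma+s}$. Therefore $0\le\delta_s\le\tau k_s$, where $k_s'=G_{\sigma+s}k_s$ and $k_0=f$. The function $k_s$ is deterministic, does not depend on $y$, and satisfies
\[
\int k_T\le\Big(\int f\Big)\exp\int_0^T\chi(\sigma+s)\,ds .
\]
Let $k$ be a limit point of $k_T/T$ along a sequence realising $K(\sigma)$. We obtain $\mu_{\s 	ilde\sigma,y}$-free form of the comparison, namely
\[
\mu_{\sigma,y+\tau f}(\rho)\le\mu_{\sigma,y}\big(\rho(\cdot+\tau k)\big).
\]
Differentiating at $\tau=0$ gives (\ref{cov}).

\textbf{Step 2.} Suppose first that the density $\rho$ of $\nu$ belongs to $C^1_b$. Integration by parts and translation invariance give $\pi(\nabla\rho)(x)=\cD(\nu)$ for every $x$. In particular $\cD(\nu)\ge0$. Let
\[
F(\psi)=\E\big(f,m_\sigma(h+\sigma\psi+\sqrt\sigma Z)\big).
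\]
Conditioning on $Y$, and using (\ref{cov}) and (\ref{obs}),
\begin{align*}
\nu(X)&=\E\Cov_{\mu_{\sigma,Y}}(\rho,X)+\E\big[\rho(\phi)\,(f,m_\sigma(Y))\big]\\
&\le K(\sigma)\cD(\nu)\int f+\nu(F).
\end{align*}
The function $F$ is Lipschitz, so the resulting inequality is continuous in $\rho\in L^2(\pi)$. Truncation and Gaussian mollification preserve monotonicity and translation invariance. Hence this inequality, and $\cD(\nu)\geq0$, extend to all of $\cI$. Subtracting $\pi(X)=\pi(F)$ gives (\ref{coreeq}).
\end{proof}

The first application shows that the dissipation is superlinear when the excess is large.

\begin{proposition}\label{super}
For all $\nu\in\cI$ and all constant $z\ge0$,
\[
\cM(\nu)\le C\big(1+\sqrt{\cD(\nu)}\big),\qquad M(z)\le C(1+\sqrt z).
\]
\end{proposition}

\begin{proof}
Let $s_*\le s\le\eps^{-2}$ and $z=s^{11/8}$. Apply (\ref{coreeq}) with $f=1$ and $\sigma=s$, and bound the last term by (\ref{sl0}) with $\kappa=0$ and $g=z$. Since $\Sigma_{s,z}1\le m_s(z)/z$ by (\ref{ghs}), Proposition \ref{large}(iii) and (\ref{K}) give
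\[
\cM\le\frac Cs\cD+2s^{3/8}+(1-cs^{-1/4})\cM,\qquad\text{whence}\qquad\cM\le C_1(s^{-3/4}\cD+s^{5/8}).
\]
Let $\cM$ be so large that $s:=(\cM/2C_1)^{8/5}\ge s_*$. If $s\le\eps^{-2}$, we get $\cD\ge c\cM^{11/5}$.

If $s>\eps^{-2}$, then $|a|\le C\cM^{4/5}$. Using $\cD(\pi)=0$, the coupling (\ref{couple}) and $(\phi+w)^3-\phi^3\ge w^3/4$, we get $\cD\ge\frac\lambda4\cM^3-C\cM^{9/5}$.

In both cases $\cD\ge c\cM^2$ for $\cM\ge C$, which is the first bound. For the second, take $h=0$ and $\nu=\mu_{0,z}$, for which $\cM=M(z)$ and $\cD=z$.
\end{proof}

\begin{lemma}\label{susc}
If $\sigma\ge s_*$ outside a set $A$ with $|A|\ge1$, then $\chi(\sigma)\le C|A|^2$.
\end{lemma}

\begin{proof}
By (C1) we may take $\sigma=s_*\one_{A^c}$. Let $v=G_\sigma1$. By (\ref{sl1}) with $\kappa=s_*\one_A$ and the Cauchy--Schwarz inequality,
\[
\|v\|_\infty\le C+s_*\|G_*\|_2\|v\|_\infty^{1/2}\Big(\int_Av\Big)^{1/2},\qquad\text{so}\qquad\|v\|_\infty\le C+C\int_Av .
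\]
Again by (\ref{sl1}) and (C1), $\int_Av=\int G_\sigma\one_A\le C|A|+C(\one_A,G_0\one_A)$. Let $X=(\one_A,\phi)/|A|$. By convexity and (C1), $\log\mu_{0,0}(e^X)\le M(1)$. Since $X$ is symmetric,
\[
(\one_A,G_0\one_A)=|A|^2\mu_{0,0}(X^2)\le2|A|^2e^{M(1)}\le C|A|^2 .\qedhere
\]
\end{proof}

\section{Weak spatial mixing}

Our aim is to absorb the last term of (\ref{coreeq}) into its left-hand side. We assume (H1) and (H2), and take $\eps$ so small that $H:=\eps^{-2}\ge2|h|+2$. For $\ell\ge2$, set
\[
f=\one_{B_1},\qquad\sigma_0=s_*\one_{B_\ell^c}.
\]
Note that $\int f\ge1$. The constants in this section do not depend on $\ell$ or $h$. No relation between $L$ and $\ell$ is needed, and some of the sets below may be empty.

\begin{theorem}\label{influence}
Let $\ell=C_2(1+|h|^{-4})$ with $C_2$ large enough. There is a function $\bar v\ge0$ with $s_*\int_{B_\ell^c}\bar v\le\frac12$ such that
\[
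\Sigma_{\sigma_0,y}f\le\bar v\quad\text{on }B_\ell^c
\]
for every field $y$ with $y=h$ on $B_\ell$ and $\|y\|_\infty\le H/2$.
\end{theorem}

The proof is at the end of the section, after three auxiliary results. The first says that a field of size $H$ outside $B_R$ has a bounded effect at a bounded distance inside. For $R\ge1$, $D\ge1$ and $c_1:=c_0/8$, define
\begin{gather*}
H_R=H\one_{B_R^c},\qquad d(x)=(R-|x|)_+,\\
\zeta=\min\big\{\eps^{-1},\max\{1,(D/d)^4\}\big\},\qquad B'=\{d\ge D\}=\{\zeta=1\}.
\end{gather*}
Observe that $H_R\le\zeta^2\one_{B'^c}$.

\begin{lemma}\label{layer}
The constant $D$ can be chosen so that, for every $R$,
\[
m_0(H_R)\le C\zeta\quad\text{on }\Lambda,\qquad G_{s_*\zeta}(\zeta^2\one_{B'^c})\le Ce^{-c_1d}\quad\text{on }B' .
\]
\end{lemma}

\begin{proof}
Split $B'^c$ into the layers $J_j=\{16^j<\zeta\le16^{j+1}\}$, $j\ge0$. Let $j\ge1$ be such that $J_j\ne\emptyset$, and put $S=s_*16^{j-1}\le\eps^{-2}$ and $I_j=\{\zeta\le16^{j-1}\}$. Then $d<D2^{-j}$ on $J_j$ and $d\ge D2^{1-j}$ on $I_j$. So $\dist(\cdot,J_j)\ge d/2$ on $I_j$, and (\ref{tail}) gives
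\[
G_S\one_{J_j}\le\frac CSe^{-c_1(D2^j+d)}\quad\text{on }I_j .
\]
Apply (\ref{sl2}) with $\sigma=s_*\zeta$ and $\kappa=(S-s_*\zeta)_+\le S\one_{I_j}$. Proposition \ref{large}(ii) gives $G_*e^{-c_1d}\le Ce^{-c_1d}$, because $d$ is $1$-Lipschitz. Hence
\begin{align}\label{lay}
G_{s_*\zeta}\one_{J_j}\le G_S\one_{J_j}+G_*\big(S\one_{I_j}G_S\one_{J_j}\big)\le Ce^{-c_1(D2^j+d)}\quad\text{on }I_j,
\end{align}
with $C$ independent of $D$. Fix $D$ so large that $C\sum_{j\ge1}256^{j+1}e^{-c_1D2^j}\le1/(4s_*)$. Summing (\ref{lay}) over $j\geq1$, and using (\ref{tail}) for $J_0$, gives the second bound.

For the first bound, let $g=Q\zeta^2$ with a constant $Q\ge1$. Given $x$, let $j_x\ge1$ be the smallest index with $x\in I_{j_x}$. Outside $\bigcup_{j\ge j_x}J_j$ we have $\zeta\le256\zeta(x)$. By (C1), (C2), (\ref{lay}) and Proposition \ref{super},
\[
m_{s_*\zeta}(g)(x)\le M\big(256^2Q\zeta(x)^2\big)+\frac Q{4s_*}\le\frac Q{2s_*}\zeta(x)
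\]
if $Q$ is a large enough constant. Now let $v=m_0(H_R)$ and $b=\max(v/\zeta)$. Then $H_R+s_*\zeta v\le(1+s_*b/Q)g$. By (\ref{sl0}) with $\sigma=0$ and $\kappa=s_*\zeta$, and by (\ref{ghs}),
\[
v\le(3+s_*b/Q)\,m_{s_*\zeta}(g)\le\Big(\frac{3Q}{2s_*}+\frac b2\Big)\zeta .
\]
Thus $b\le3Q/s_*$.
\end{proof}

The second result says that a small extra field on an annulus compensates for any change of the boundary field.

\begin{lemma}\label{sprinkle}
For every $N\in\mathbb N$ there is $R_N\ge8D$ with the following property. Let $R_N\le R\le\ell$, $A=B_R\setminus B_{R/2}$ and $\eta=R^{-1/2}$. Then, for every field $y$,
\[
\big(f,m_{\sigma_0}(y+H_R)\big)\le\big(f,m_{\sigma_0}(y-H_R+\eta\one_A)\big)+R^{-N}.
\]
\end{lemma}

\begin{proof}
Let $n=2N+32$. There are four steps.

\textbf{Step 1.} We condition on the boundary layer. Couple $\phi^-\sim\mu_{\sigma_0,y-H_R}$ below $\phi^+\sim\mu_{\sigma_0,y+H_R}$. By (C1), (C2) and Lemma \ref{layer}, $\E[\phi^+-\phi^-]\le C\zeta$. Put
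\[
\kappa_0=s_*\zeta\one_{B'^c},\qquad\sigma_1=\sigma_0+\kappa_0,\qquad\bar\sigma=\sigma_1+s_*\one_{B'}\ge s_*\zeta .
\]
The $\kappa_0$-observations of $\phi^-$ and $\phi^+$, with the same $Z$, are $Y$ and $Y+\delta$, where $\delta=2H_R+\kappa_0(\phi^+-\phi^-)\ge0$. Thus $\E\delta\le C\zeta^2\one_{B'^c}$. Set
\[
q=G_{\bar\sigma}\delta,\qquad\|q\|=\int_{B'}q\,e^{c_1d}.
\]
Lemma \ref{layer} gives $\E\|q\|\le CR^3$. In view of (\ref{obs}), it suffices to prove that, for fixed $Y$ and $\delta\ge0$,
\begin{align}\label{goal}
\big(f,m_{\sigma_1}(Y+\delta)\big)\le\big(f,m_{\sigma_1}(Y+\eta\one_A)\big)+C_nR^{12-n/2}\|q\| .
\end{align}
From now on $Y$ and $\delta$ are frozen. Lemma \ref{susc} gives $\chi(\sigma_1)\le CR^6$, and then (\ref{sl2}) gives
\begin{align}\label{start}
\int_{B'}G_{\sigma_1}\delta\le\big(1+s_*\chi(\sigma_1)\big)\int_{B'}q\le CR^6\|q\| .
\end{align}

\textbf{Step 2.} We describe one resampling. Call a pair of non-negative functions $(e,\omega)$ \emph{admissible} if there are random variables $\phi,\phi',w$ with
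\[
\phi\sim\mu_{\sigma_1,Y+\delta},\qquad\phi'\sim\mu_{\sigma_1,Y+e},\qquad\phi\le\phi'+w,\qquad w\ge0,\qquad\E w=\omega .
\]
Take such a pair and a set $U\subset B'$. Put $\kappa=s_*\one_{B'\setminus U}$ and $\sigma_U=\sigma_1+\kappa$, so that $\sigma_U+s_*\one_U=\bar\sigma$. Let $Y'$ be the $\kappa$-observation of $\phi'$, and let $\delta'=\delta+\kappa w$. With the same $Z$, the $\kappa$-observation of $\phi$ is at most $Y'+\delta'$. Hence
\begin{align}\label{dom}
\mu_{\sigma_1,Y+\delta}\preceq\E\,\mu_{\sigma_U,Y'+\delta'} .
\end{align}
We also record that
\begin{align}\label{Gamma}
\Gamma(U):=\int_UG_{\bar\sigma}\E\delta'\le\int_Uq+s_*\int_{B'\setminus U}\omega\,G_*\one_U .
\end{align}
Let $\eta'=\eta/n$, and let $\tau$ be uniform on $[0,\eta']$ and independent of the rest. Define
\[
\nu_+=\E\,\mu_{\sigma_U,Y'+\delta'+\tau\one_U},\qquad\nu_-=\E\,\mu_{\sigma_U,Y'+\tau\one_U}.
\]
By (\ref{dom}), (C1) and (\ref{obs}),
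\[
\mu_{\sigma_1,Y+\delta}\preceq\nu_+,\qquad\nu_-\preceq\nu_+,\qquad\nu_-\preceq\mu_{\sigma_1,Y+e+\eta'\one_U}.
\]
Gluing the three ordered couplings shows that $(e+\eta'\one_U,\omega')$ is admissible, where $\omega'$ is the difference of the means of $\nu_+$ and $\nu_-$. By (C2) and (C1), $\omega'\le G_{\sigma_1}\E\delta'$. So (\ref{start}) gives
\begin{align}\label{glob}
\int_{B'}\omega'\le CR^6\Big(\|q\|+\int_{B'}\omega\Big).
\end{align}

On $U$ there is a better bound. Write $m=m_{\sigma_U}$. Since $m$ is a gradient,
\begin{align*}
&\int_0^{\eta'}\big(\one_U,m(Y'+\delta'+\tau\one_U)-m(Y'+\tau\one_U)\big)\,d\tau\\
&\qquad=\int_0^1\big(\delta',m(Y'+\theta\delta'+\eta'\one_U)-m(Y'+\theta\delta')\big)\,d\theta\le2\big(\delta',m(\eta'\one_U/2)\big),
\end{align*}
where the inequality is (C2). By (C1), $m(\eta'\one_U/2)\le M(1)$. Lemma \ref{SL} with $\kappa=s_*\one_U$ then gives $m(\eta'\one_U/2)\le CG_{\bar\sigma}\one_U$. Therefore
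\begin{align}\label{locl}
\int_U\omega'\le\frac C{\eta'}\,\Gamma(U).
\end{align}

\textbf{Step 3.} We iterate on shrinking annuli. For $0<t\le R/8$, let
\[
U_t=\big\{x:\big||x|-3R/4\big|<t\big\}\subset A\cap B' .
\]
On $U_t$ we have $d\ge R/8$. Let $b=R/(32n)$. We construct $t_0>\dots>t_n$ and admissible pairs $(e_k,\omega_k)$, and write $\alpha_k=\int_{U_{t_k}}\omega_k$ and $\beta_k=\int_{B'}\omega_k$.

Start from $t_0=R/8$, $e_0=0$ and $\omega_0=m_{\sigma_1}(Y+\delta)-m_{\sigma_1}(Y)$. By (C2) and (\ref{start}), $\alpha_0\le\beta_0\le CR^6\|q\|$.

Given step $k$, we average (\ref{Gamma}) over $U=U_t$ with $t\in[t_k-2b,t_k-b]$. By (\ref{tail}), the average of $\one_{U_t^c}G_*\one_{U_t}$ is at most $C/b$ everywhere, and at most $Ce^{-c_1b}$ outside $U_{t_k}$. So there is $t_{k+1}$ in this interval with
\[
\Gamma(U_{t_{k+1}})\le\frac Cb\alpha_k+Ce^{-c_1b}(\beta_k+\|q\|).
\]
Apply Step 2 with $U=U_{t_{k+1}}$ to obtain $(e_{k+1},\omega_{k+1})$. By (\ref{glob}) and (\ref{locl}),
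\[
\beta_k\le C_nR^{6(k+1)}\|q\|,\qquad\alpha_{k+1}\le C_nR^{-1/2}\alpha_k+C_nR^{6n+7}e^{-c_1b}\|q\| .
\]
After $n$ steps we have
\[
t_n\ge R/16,\qquad e_n\le\eta\one_A,\qquad\alpha_n\le C_nR^{6-n/2}\|q\| .
\]

\textbf{Step 4.} We pass to the centre. Use (\ref{dom}) for the pair $(e_n,\omega_n)$ and $U=B_{3R/4}$. Since $f\le\one_U$, (C2), (\ref{obs}) and (\ref{sl2}) give
\[
\big(f,m_{\sigma_1}(Y+\delta)\big)-\big(f,m_{\sigma_1}(Y+e_n)\big)\le\int_UG_{\sigma_U}\E\delta'\le CR^6\,\Gamma(U).
\]
A point of $B'\setminus U$ either lies in $U_{t_n}$ or is at distance at least $R/16$ from $U$. So (\ref{Gamma}) and (\ref{tail}) give
\[
\Gamma(U)\le C\alpha_n+Ce^{-c_1R/16}(\beta_n+\|q\|)\le C_nR^{6-n/2}\|q\| .
\]
Since $e_n\le\eta\one_A$, this proves (\ref{goal}).
\end{proof}

We now remove the extra field. This is the only place where (H2) matters. For $R\le\ell$ define
\[
V(R)=\big(f,\,m_{\sigma_0}(h\one_{B_R}+H_R)-m_{\sigma_0}(h\one_{B_R}-H_R)\big).
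\]
By (C1), $V(R)$ bounds the oscillation of $(f,m_{\sigma_0}(y))$ over all fields with $y=h$ on $B_R$ and $\|y\|_\infty\le H$.

\begin{proposition}\label{wsm}
For every $N\in\mathbb N$, we have $V(R)\le C_NR^{-N}$ whenever $C_N(1+|h|^{-4})\le R\le\ell$.
\end{proposition}

\begin{proof}
By the symmetry $\phi\mapsto-\phi$ we may assume $h>0$. By (C1), (C2) and Lemma \ref{layer}, $V(R)\le C$ for $R\ge D+1$.

Let $R\ge R_N$, with $A$ and $\eta$ as in Lemma \ref{sprinkle}. For $\theta\ge0$ put
\[
F_\pm(\theta)=\big(f,m_{\sigma_0}(h\one_{B_{R/2}}+\theta\one_A\pm H_R)\big).
\]
By (C3), $F_+-F_-$ is non-increasing, and its value at $\theta=h$ is $V(R)$. By Lemma \ref{sprinkle}, $F_+(\theta)\le F_-(\theta+\eta)+R^{-N}$. Therefore
\begin{align*}
hV(R)&\le\int_0^h\big[F_-(\theta+\eta)-F_-(\theta)\big]d\theta+hR^{-N}\\
&=\int_0^\eta\big[F_-(h+\theta)-F_-(\theta)\big]d\theta+hR^{-N}\le\eta V(R/2)+hR^{-N}.
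\end{align*}
In the last inequality we used that all the fields involved equal $h$ on $B_{R/2}$ and are bounded by $H$. For $R\ge\max\{R_N,h^{-4}\}$ we obtain
\[
V(R)\le R^{-1/4}V(R/2)+R^{-N}.
\]
Iterating $4N$ times proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{influence}]
Write $\mu=\mu_{\sigma_0,y}$, $X=(f,\phi)$, $v=\Sigma_{\sigma_0,y}f$ and $F(\cdot)=(f,m_{\sigma_0}(\cdot))$. By (C2) and Lemma \ref{susc}, $0\le v\le\chi(\sigma_0)\le C\ell^6$.

Let $A=B_\ell\setminus B_{\ell/2}$, $g=\ell^{-5}\one_A$ and $T=(g,\phi)-\mu((g,\phi))$. By (C2),
\[
\mu(e^{\pm T})\le\exp\big(\tfrac12(g,G_{\sigma_0}g)\big)\le C .
\]
The function $\sinh T-T$ is increasing in $\phi$, so (C1) gives
\begin{align*}
(g,v)&=\Cov_\mu(X,T)\le\Cov_\mu(X,\sinh T)\\
&=\tfrac12\mu(e^T)\big(F(y+g)-F(y)\big)+\tfrac12\mu(e^{-T})\big(F(y)-F(y-g)\big)\le CV(\ell/2).
\end{align*}
Proposition \ref{wsm} with $N=20$ now yields
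\[
\|\one_Av\|_2^2\le C\ell^6\int_Av\le C\ell^{11}V(\ell/2)\le C\ell^{-9}.
\]
By (\ref{sl1}), $v\le G_*(f+s_*\one_{B_\ell}v)$. Split $B_\ell$ into $B_{\ell/2}$ and $A$, and use (\ref{tail}) and $\|G_*\|_2\le C$. For $x\notin B_\ell$ we get
\[
v(x)\le\bar v(x):=C\ell^6e^{-c_1(|x|-\ell/2)}+C\min\big\{\ell^{-9/2},\,\ell^6e^{-c_1(|x|-\ell)}\big\}.
\]
The function $\bar v$ does not depend on $y$. Integrating separately over $B_{2\ell}\setminus B_\ell$ and $B_{2\ell}^c$ gives $\int_{B_\ell^c}\bar v\le C\ell^{-3/2}$. This is at most $1/(2s_*)$ when $C_2$ is large.
\end{proof}

\section{Exponential contractivity}

We now combine Theorems \ref{core} and \ref{influence} with the comparison argument of \cite{SZZ}.

\begin{theorem}\label{contr}
Suppose that (H1) and (H2) hold. There is a constant $C$ such that, with $\gamma=\exp(-C(1+|h|^{-24}))$, the following hold for all $L\in\mathbb N$ and $t\ge1$.
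\begin{itemize}
\item[(i)] For all small $\eps$, all $u,u'\in\R^\Lambda$ and all $x\in\Lambda$,
\begin{align}\label{latt}
\E|\phi_t(u)(x)-\phi_t(u')(x)|\le Ce^{-\gamma t}+C_{L,h}\,\eps .
\end{align}
\item[(ii)] For all $u,u'\in E_L$,
\begin{align}\label{cont}
\E\|\Phi_L(t;u)-\Phi_L(t;u')\|_{L^1_\varrho}\le Ce^{-\gamma t}.
\end{align}
\end{itemize}
\end{theorem}

\begin{proof}
There are three steps.

\textbf{Step 1.} We consider a solution that dominates the given ones. Let $b=\max\{\|u\|_\infty,\|u'\|_\infty\}$. Let $\phi^+$ solve (\ref{sde}) with initial law $\nu_0=\pi(\,\cdot\mid\phi\ge b)$, the initial value being independent of $W$. The density $\rho$ of $\nu_0$ is bounded, increasing and translation invariant. By reversibility, the law $\nu_t$ of $\phi^+_t$ has density $\psi\mapsto\E\rho(\phi_t(\psi))$. By (\ref{comp}), this density has the same three properties, so $\nu_t\in\cI$.

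Write $\cM(t)=\cM(\nu_t)$ and $\cD(t)=\cD(\nu_t)$. Take expectations in (\ref{sde}). The noise disappears, and so does the Laplacian, by translation invariance. Hence
\begin{align}\label{ode}
\cM'(t)=-\cD(t)\le0 .
\end{align}
By Proposition \ref{super}, $\cM'\le-c\cM^2$ as long as $\cM\ge C$. Therefore $\cM(1)\le C$, whatever the value of $b$.

We also need a crude moment bound. For even $p$, put $N_p(t)=\nu_t(\phi(0)^p)$. Use It\^o's formula for (\ref{sde}), the inequality $\int\phi^{p-1}\Delta\phi\le0$, the bound on $a$ and Young's inequality. They give
\[
N_p'\le-c_pN_p^{1+2/p}+C_{p,h}\,\eps^{-p-2}.
\]
So $N_p(t)\le C_{p,h}\eps^{-p}$ for $t\ge1$. The same bound holds for $\pi$, by stationarity.

\textbf{Step 2.} We show that $\cM(t)$ decays exponentially. Let $t\ge1$, and apply Theorem \ref{core} to $\nu_t$, with $\sigma=\sigma_0$ and $f$ as in Theorem \ref{influence}. Both $Y$ and $Y+\sigma_0w$ equal $h$ on $B_\ell$. Let $\Omega_0$ be the event that both are bounded by $H/2$. On $\Omega_0$, Theorem \ref{influence} applies along the segment joining them. On $\Omega_0^c$ we use (C2). Thus
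\[
\big(f,m_{\sigma_0}(Y+\sigma_0w)-m_{\sigma_0}(Y)\big)\le s_*\int_{B_\ell^c}\bar v\,w+\one_{\Omega_0^c}\,s_*\chi(\sigma_0)\int w .
\]
The first term has expectation at most $\frac12\cM(t)$.

For the second term, each coordinate of $Y$ and of $Y+\sigma_0w$ has $p$-th moment at most $C_{p,h}\eps^{-3p/2}$. Since $H=\eps^{-2}$, a union bound gives $\mathbb P(\Omega_0^c)\le C_{p,L,h}\,\eps^{p/2-3}$. Also $\E w(x)^2\le C_h\eps^{-2}$. With $p=14$, the Cauchy--Schwarz inequality bounds the expectation of the second term by $C_{L,h}\eps$.

By (\ref{K}) and Lemma \ref{susc}, $2K(\sigma_0)\le\exp(C\ell^6)\le1/\gamma$. Since $\int f\ge1$, (\ref{coreeq}) becomes
\[
\cM(t)\le\gamma^{-1}\cD(t)+C_{L,h}\,\eps .
\]
Together with (\ref{ode}) and $\cM(1)\le C$, this gives
\begin{align}\label{plus}
\E\phi_t^+(x)-\pi(\phi(x))=\cM(t)\le Ce^{-\gamma t}+C_{L,h}\,\eps .
\end{align}

\textbf{Step 3.} We return to $u$ and $u'$. Let $\phi^-$ be driven by the same noise, with initial law $\pi(\,\cdot\mid\phi\le-b)$. Applying (\ref{plus}) to $-\phi^-$, whose field is $-h$, gives the same bound for $\pi(\phi(x))-\E\phi^-_t(x)$. By (\ref{comp}), both $\phi_t(u)$ and $\phi_t(u')$ lie between $\phi_t^-$ and $\phi_t^+$. Hence
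\[
\E|\phi_t(u)(x)-\phi_t(u')(x)|\le\E\phi^+_t(x)-\E\phi^-_t(x),
\]
which proves (\ref{latt}).

For smooth $u,u'$, multiply (\ref{latt}) by $\eps^3\varrho(x)$, sum over $x\in\eps\mathbb Z^3$, and let $\eps\to0$ with $L$ fixed. Lower semicontinuity and Fatou's lemma give (\ref{cont}). The same two facts, with the continuity of the solution map, extend (\ref{cont}) to $E_L$.
\end{proof}

\section{Exponential mixing}

We first treat tori, with constants independent of their size, and then let the size tend to infinity. Let $P^L_t$ be the semigroup of (\ref{spde}), and let $\gamma$ be as in Theorem \ref{contr}.

\begin{theorem}\label{mix}
Suppose that (H1) and (H2) hold, and let $L\in\mathbb N$.
\begin{itemize}
\item[(i)] Equation (\ref{spde}) has a unique invariant measure $\pi_L$ on $E_L$, and
\[
\sup_{u\in E_L}W_1\big(P^L_t(u,\cdot),\pi_L\big)\le Ce^{-\gamma t},\qquad t\ge1 .
\]
\item[(ii)] The semigroup is symmetric in $L^2(\pi_L)$, and its spectral gap is at least $\gamma$:
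\[
\|P_t^LF-\pi_L(F)\|_{L^2(\pi_L)}\le e^{-\gamma t}\|F-\pi_L(F)\|_{L^2(\pi_L)},\qquad t\ge0 .
\]
\end{itemize}
\end{theorem}

\begin{proof}
(i) By (\ref{cdfi}) and the Markov property, the laws $P_t^L(0,\cdot)$, $t\ge1$, are tight in $E_L$. The semigroup is Feller, so the Krylov--Bogoliubov theorem gives an invariant measure $\pi_L$. Integrating (\ref{cont}) against $\pi_L(du')$ gives the estimate, and the estimate implies uniqueness.

(ii) Let $F_1,F_2$ be bounded Lipschitz functions of finitely many pairings with test functions. For a process $\Psi$ and fixed $t$, put
\[
c_T(\Psi)=\E\big[F_1(\Psi_T)F_2(\Psi_{T+t})-F_2(\Psi_T)F_1(\Psi_{T+t})\big].
\]
This vanishes for the stationary solution of (\ref{sde}). By (\ref{latt}), it is $O(e^{-\gamma T}+\eps)$ for the lattice solution started at $0$. So it is $O(e^{-\gamma T})$ for $\Phi_L(\cdot\,;0)$. By (\ref{cont}), the same bound holds for the stationary solution of (\ref{spde}), for which $c_T$ does not depend on $T$. Hence $c_T=0$ for that solution, and $P_t^L$ is symmetric.

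By (i), $\|P_t^LF_1-\pi_L(F_1)\|_\infty\le C_{F_1}e^{-\gamma t}$ for $t\ge1$. So the spectral measure of $F_1-\pi_L(F_1)$ is supported in $[\gamma,\infty)$. Such functions $F_1$ are dense in $L^2(\pi_L)$, and the claim follows.
\end{proof}

\begin{theorem}\label{whole}
Suppose that (H1) and (H2) hold, and let $t\ge1$.
\begin{itemize}
\item[(i)] The measures $\pi_L$ and $P_t^L(u,\cdot)$, for $L\in\mathbb N$ and $u\in E_L$, form a tight family on $H^{-5}_{\rm loc}(\R^3)$.
\item[(ii)] Let $L_n\to\infty$ and let $u_n\in E_{L_n}$ be arbitrary. If $\pi_{L_n}\to\pi_\infty$ and $P_t^{L_n}(u_n,\cdot)\to\nu$ weakly, then $W_1(\nu,\pi_\infty)\le Ce^{-\gamma t}$.
\item[(iii)] Let $P_t$ be a Markov semigroup on a space of distributions on $\R^3$. Suppose that for each state $u$ there are $u_L\in E_L$ with $P^L_t(u_L,\cdot)\to P_t(u,\cdot)$ weakly as $L\to\infty$, for all $t\geq1$. Then $\pi_L$ converges to a limit $\pi_\infty$, we have $\sup_uW_1(P_t(u,\cdot),\pi_\infty)\le Ce^{-\gamma t}$, and $P_t$ has no invariant measure other than $\pi_\infty$.
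\end{itemize}
\end{theorem}

\begin{proof}
(i) By (\ref{ghs}), $\Sigma_{0,h}1\le M(|h|)/|h|$. Hence, on the lattice,
\[
\pi\big((\psi,\phi)^2\big)\le C_h\big(\|\psi\|_1^2+\|\psi\|_2^2\big).
\]
Combine this with (\ref{latt}) and let $\eps\to0$. For $\psi$ supported in a cube $Q\subset\R^3$, we get
\[
\E|\langle\Phi_L(t;u),\psi\rangle|\le C_{h,Q}\|\psi\|_\infty,
\]
uniformly in $L$ and $u$, and hence also under $\pi_L$. After a smooth cut-off and an expansion in Fourier series, this bounds the expected local $H^{-4}$ norms. Tightness follows.

(ii) Run the solution from $u_n$ and a stationary solution with the same noise. By (i), their joint laws at time $t$ have a limit point, which is a coupling of $\nu$ and $\pi_\infty$. By lower semicontinuity, it inherits (\ref{cont}).

(iii) By (ii), every limit point of $(\pi_L)$ is within $Ce^{-\gamma t}$ of $P_t(u,\cdot)$, for every $u$ and $t\ge1$. Letting $t\to\infty$ shows that the limit point is unique and attracts every initial law.
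\end{proof}

\begin{remark}
Hypothesis (H2) cannot be dropped, by \cite{CGW}. The exponent $24$ in $\gamma$ is not expected to be sharp. The intrinsic solution theory on $\R^3$ in \cite{DHYZ} is written for $h=0$, and we have not repeated it for $h\neq0$. For this reason Theorem \ref{whole} is formulated for limits of periodic solutions. Parts (i) and (ii) need no further assumption.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ABBD} O. Abdelghani, R. Bauerschmidt, T. Bodineau and B. Dagallier, The Ding--Song--Sun inequality for a class of even ferromagnets, arXiv:2609.08980.

\bibitem{AP} M. Aizenman and R. Peled, A power-law upper bound on the correlations in the 2D random field Ising model, Comm. Math. Phys. 372 (2019).

\bibitem{BD} R. Bauerschmidt and B. Dagallier, Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures, Comm. Pure Appl. Math. 77 (2024); arXiv:2202.02295.

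\bibitem{BDW} R. Bauerschmidt, B. Dagallier and H. Weber, Holley--Stroock uniqueness method for the $\varphi^4_2$ dynamics, arXiv:2504.08606.

\bibitem{BFS1} D. Brydges, J. Fr\"ohlich and A. Sokal, The random-walk representation of classical spin systems and correlation inequalities. II. The skeleton inequalities, Comm. Math. Phys. 91 (1983).

\bibitem{BFS2} D. Brydges, J. Fr\"ohlich and A. Sokal, A new proof of the existence and nontriviality of the continuum $\varphi^4_2$ and $\varphi^4_3$ quantum field theories, Comm. Math. Phys. 91 (1983).

\bibitem{CGW} A. Chandra, T. Gunaratnam and H. Weber, Phase transitions for $\phi^4_3$, Comm. Math. Phys. 392 (2022).

\bibitem{CE} Y. Chen and R. Eldan, Localization schemes: a framework for proving mixing bounds for Markov chains, arXiv:2203.04163.

\bibitem{DSS} J. Ding, J. Song and R. Sun, A new correlation inequality for Ising models with external fields, Probab. Theory Related Fields 186 (2023).

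\bibitem{DG} P. Duch and M. Gubinelli, Mass gap for the fractional $\Phi^4_2$ model, arXiv:2611.17119.

\bibitem{DHYZ} P. Duch, M. Hairer, J. Yi and W. Zhao, Ergodicity of infinite volume $\Phi^4_3$ at high temperature, arXiv:2508.07776.

\bibitem{El} R. Eldan, Thin shell implies spectral gap up to polylog via a stochastic localization scheme, Geom. Funct. Anal. 23 (2013).

\bibitem{EM} R. Ellis and J. Monroe, A simple proof of the GHS and further inequalities, Comm. Math. Phys. 41 (1975).

\bibitem{FSS} J. Fr\"ohlich, B. Simon and T. Spencer, Infrared bounds, phase transitions and continuous symmetry breaking, Comm. Math. Phys. 50 (1976).

\bibitem{GJ} J. Glimm and A. Jaffe, Quantum Physics: A Functional Integral Point of View, 2nd ed., Springer, 1987.

\bibitem{GRS} F. Guerra, L. Rosen and B. Simon, Correlation inequalities and the mass gap in $P(\phi)_2$. III, Comm. Math. Phys. 41 (1975).

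\bibitem{H} M. Hairer, A theory of regularity structures, Invent. Math. 198 (2014).

\bibitem{HM} M. Hairer and K. Matetski, Discretisations of rough stochastic PDEs, Ann. Probab. 46 (2018).

\bibitem{HMa} M. Hairer and J. Mattingly, The strong Feller property for singular stochastic PDEs, Ann. Inst. Henri Poincar\'e Probab. Stat. 54 (2018).

\bibitem{HS} M. Hairer and P. Sch\"onbauer, The support of singular stochastic partial differential equations, Forum Math. Pi 10 (2022).

\bibitem{KM} Y.-H. Kim and E. Milman, A generalization of Caffarelli's contraction theorem via (reverse) heat flow, Math. Ann. 354 (2012).

\bibitem{Le} J. Lebowitz, GHS and other inequalities, Comm. Math. Phys. 35 (1974).

\bibitem{Li} E. Lieb, A refinement of Simon's correlation inequality, Comm. Math. Phys. 77 (1980).

\bibitem{MO} F. Martinelli and E. Olivieri, Approach to equilibrium of Glauber dynamics in the one phase region. I. The attractive case, Comm. Math. Phys. 161 (1994).

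\bibitem{MW} J.-C. Mourrat and H. Weber, The dynamic $\Phi^4_3$ model comes down from infinity, Comm. Math. Phys. 356 (2017).

\bibitem{Ne} C. Newman, Inequalities for Ising models and field theories which obey the Lee--Yang theorem, Comm. Math. Phys. 41 (1975).

\bibitem{Ott} S. Ott, Weak mixing and analyticity of the pressure in the Ising model, Comm. Math. Phys. 377 (2020).

\bibitem{PW} Y. Peres and P. Winkler, Can extra updates delay mixing?, Comm. Math. Phys. 323 (2013).

\bibitem{SS} R. Schonmann and S. Shlosman, Complete analyticity for 2D Ising completed, Comm. Math. Phys. 170 (1995).

\bibitem{SZZ} S. Shang, J. Zhai and T. Zhang, Ergodicity of stochastic reaction-diffusion equations on unbounded domains driven by space-time white noise, arXiv:2606.26619.

\bibitem{Si} B. Simon, Correlation inequalities and the decay of correlations in ferromagnets, Comm. Math. Phys. 77 (1980).

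\bibitem{SG} B. Simon and R. Griffiths, The $(\phi^4)_2$ field theory as a classical Ising model, Comm. Math. Phys. 33 (1973).

\bibitem{ZZ} R. Zhu and X. Zhu, Lattice approximation to the dynamical $\Phi^4_3$ model, Ann. Probab. 46 (2018).

\end{thebibliography}

\end{document}
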